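\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\def\E{{\bf E}\,}
\def\Tr{\mathop{\rm Tr}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}
\def\CV{{\cal V}}
\def\CL{{\cal L}}
\def\CS{{\cal S}}
\def\eps{\varepsilon}
\def\vs{\vskip 0.25cm\noindent}

\begin{document}

\title{EVEN WALKS AND THE TRACY--WIDOM LAW\\ IN THE SACHDEV--YE--KITAEV MODEL}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the extreme eigenvalues of the Sachdev--Ye--Kitaev Hamiltonian with $n$ Majorana fermions and Gaussian couplings of even order $q$. Let $D=2^{n/2-1}$ be the dimension of a parity sector. We prove that if $\binom nq\ge D^{4/3+\eps}$, then these eigenvalues, shifted by a non-random amount and viewed on the scale $D^{-2/3}$, converge to the Airy$_\beta$ process. The index $\beta\in\{1,2,4\}$ is determined by $n$ modulo $8$ and $q$ modulo $4$. The exponent $4/3$ is optimal, so the Tracy--Widom regime begins at $q/n\approx0.174$. The proof applies to Gaussian combinations of Pauli strings whose variances are small and satisfy a spectral gap condition. It is based on an operator estimate at instants that resemble the instants of broken tree structure, introduced by O.~Khorunzhiy and V.~Vengerovsky for the even walks of Wigner matrices.
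\end{abstract}

\section{Introduction}

A random many-body Hamiltonian has far fewer independent parameters than a Wigner matrix of the same size. It is an old question how much of the local spectral theory of random matrices survives this loss of randomness.

The standard test case is the Sachdev--Ye--Kitaev (SYK) model. Let $n$ be even and let $\psi_1,\dots,\psi_n$ be Hermitian matrices of size $2^{n/2}$ such that $\psi_i\psi_j+\psi_j\psi_i=2\delta_{ij}$. For a set $I=\{i_1<\dots<i_q\}$ of even cardinality put $\Psi_I={\rm i}^{q/2}\psi_{i_1}\cdots\psi_{i_q}$. The Hamiltonian is
$$
H=\frac1{\sqrt m}\sum_{|I|=q}g_I\Psi_I,\qquad m=\binom nq, \eqno(1.1)
$$
where the $g_I$ are independent standard Gaussian variables. It commutes with the parity operator $\Psi_{\{1,\dots,n\}}$. We always restrict it to one of the two eigenspaces of this operator, of dimension $D=2^{n/2-1}$.

The limiting density of states is known; it is the semicircle when $\sqrt n\ll q\le n/2$ \cite{ES,FTW}. Level statistics and their dependence on $n$ modulo $8$ were studied numerically in \cite{C,GV,YLX}, and the ground state energy was compared with the Tracy--Widom law in \cite{GV}. The physical theory of \cite{AKM} and the simulations of related ensembles in \cite{CBP} indicate that the behaviour of the edge depends on the number of couplings. The rigorous results on the largest eigenvalue \cite{BK,BKM,H} concern its leading order in various ranges of $q$. To our knowledge, Tracy--Widom fluctuations have not been proved for any choice of $q=q(n)$.

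We determine the range of $q$ where they occur. If $m\ge D^{4/3+\eps}$, then there is a non-random $\lambda_*=2+o(1)$ such that
$$
D^{2/3}\,(\lambda_{\max}(H)-\lambda_*) \eqno(1.2)
$$
has the same limiting law as in the corresponding Gaussian invariant ensemble, jointly with any fixed number of further eigenvalues. If $m=o(D^{4/3})$, then no choice of $\lambda_*$ makes (1.2) tight. We do not treat the window $m=D^{4/3+o(1)}$ between these ranges. Nor do we treat the spacings between eigenvalues below the threshold, in particular for fixed $q$.

The same exponent is known for sparse matrices with independent entries, where $m$ is the number of non-zero entries \cite{HLY,LS}. Independence is also assumed in the universality theorem of \cite{LZ} for mixing variance profiles. The theorems for correlated entries \cite{AC,AEKS} need a covariance comparable with that of a Wigner matrix. The covariance of (1.1) has rank at most $m$, which is smaller than $D^2$ by a power of $D$ unless $q/n\to1/2$.

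We use the method of high moments of \cite{SS,S}, in the version with Chebyshev polynomials of \cite{FS}. It requires walks of about $D^{1/3}$ steps. The obstacle is that their weights have signs. A pair of crossing Wick contractions gains a factor $D/m$ (cf.\ \cite{BBH}), but in a walk of $N$ steps it can be chosen in about $N^2$ ways. Term-by-term estimates of this kind stop at $m=D^{5/3}$.

The way around this has an analogue in the paper of O.~Khorunzhiy and V.~Vengerovsky \cite{KV} on Wigner matrices. They remove the tree-like parts of an even walk and look at the instants where a marked step is followed by a non-marked one, the instants of {\it broken tree structure} (BTS). Each of them forces an open self-intersection. Its price is the number of open edges divided by the dimension. We show that for (1.1) a BTS-instant corresponds to an operator whose norm is at most of order $ND/m$. This bounds a whole signed sum of walks at once, and for $N=D^{1/3}$ it is small exactly when $m\gg D^{4/3}$. The operators act on a Fock space; such spaces were used to study the norm of $H$ in \cite{BK,BKM}. A complicated walk may have only one BTS-instant. Our main new step is to cut such a walk into arcs and read them in another order, which creates many BTS-instants.

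Section 2 describes the walks and proves the estimate for BTS-instants. In Section 3 we sum over all walks. Section 4 contains the main theorem, stated for general Pauli ensembles, and the comparison of moments. Section 5 applies it to the SYK model and to quantum spin glasses. The passage from moments to eigenvalues is in the Appendix.

\section{Even closed walks of Pauli ensembles}

\subsection{Ensembles, pairings and weights}

Let $\CV$ be a vector space over ${\mathbb F}_2$ with $D^2$ elements and a non-degenerate alternating form $\langle x,y\rangle$. Let $\Psi_x$, $x\in\CV$, be Hermitian unitary $D\times D$ matrices with $\Psi_0={\bf 1}$ and
$$
\Psi_x\Psi_y\in\{\pm1,\pm{\rm i}\}\,\Psi_{x+y},\qquad
\Psi_x\Psi_y=(-1)^{\langle x,y\rangle}\Psi_y\Psi_x. \eqno(2.1)
$$
Then $\Tr\Psi_x=0$ for $x\ne0$, and the matrices $D^{-1/2}\Psi_x$ form an orthonormal basis for the Hilbert--Schmidt norm. We write $\tr=D^{-1}\Tr$. A probability measure $\mu$ on $\CV$ defines the {\it Pauli ensemble}
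$$
H=\sum_{x\in\CV}\sqrt{\mu(x)}\,g_x\Psi_x. \eqno(2.2)
$$

Its symmetry is described by a number $\sigma\in\{0,1,-1\}$ and a matrix $J$, which is either the identity or the standard symplectic matrix. Put $B^\#=JB^TJ^{-1}$. If $\sigma\ne0$, we assume that $\Psi_x^\#=\pm\Psi_x$ for all $x$ and that $\Psi_x^\#=\sigma\Psi_x$ on the support of $\mu$.

Let $X$ be a GUE matrix with $\E|X_{ij}|^2=1/D$. The {\it reference ensemble} is $W=X$ if $\sigma=0$ and $W=(X+\sigma X^\#)/\sqrt2$ otherwise. Thus
$$
\E W_{ij}W_{kl}=D^{-1}(\delta_{il}\delta_{jk}+\sigma J_{ik}J_{jl}). \eqno(2.3)
$$
It has the form (2.2), with a measure $\mu_0\le2D^{-2}$ of total mass $1+O(1/D)$.

For a real function $f$ on $\CV$ let
$$
T_f^+=\sum_xf(x)\,\Psi_x\otimes\Psi_x,\qquad T_f^-=\sum_xf(x)\,\Psi_x\otimes\Psi_x^T .
$$
Note that $\|T_f^\pm\|_{HS}=D\|f\|_2\ge\|f\|_1$. Let $\Pi^-$ and $\Pi^+$ be the orthogonal projections on the vectors $\sum e_i\otimes e_i$ and $\sum J_{ik}e_i\otimes e_k$. By (2.3), $T^-_{\mu_0}-\Pi^-$ and $T^+_{\mu_0}-\sigma\Pi^+$ have norm at most $1/D$. Throughout we assume that, for fixed $0<\eps\le1/2$ and $0\le\gamma_0<1$,
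$$
\max_x\mu(x)\le D^{-4/3-\eps}, \eqno(2.4)
$$
$$
\|T_\mu^--\Pi^-\|\le\gamma_0,\qquad \|T_\mu^+-\sigma\Pi^+\|\le\gamma_0. \eqno(2.5)
$$
All estimates are for large $D$. Constants $C$ may depend on the fixed parameters, but not on $D$ or on the number and lengths of the words in Sections 2 and 3. We put
$$
\zeta=D\max_x\mu(x),\quad \omega=D^{-1/3-\eps/2},\quad
j_*=\lfloor D^{1/3+\eps/4}\rfloor,\quad \gamma=\frac{1+\gamma_0}2 .
$$
Then $1/D\le\zeta\le D^{-\eps/2}\omega$ and $j_*\omega\le D^{-\eps/4}$.

Let $\delta\in[-\omega,\omega]$ be a parameter, to be chosen in Lemma 3.4, and let $\kappa=\delta+\sum_x\mu_0(x)$. With $H,W,W'$ independent and $W'$ a copy of $W$, define
$$
Z=\sqrt\kappa\,H+{\rm i}W',\qquad \nu=\kappa\mu-\mu_0 .
$$
The imaginary Gaussian term is the usual device for subtracting a covariance. By Wick's formula,
$$
\E F(\sqrt\kappa\,H)=\E F(W+Z) \eqno(2.6)
$$
for every polynomial $F$ in the matrix entries. We have $\E Z\otimes Z=T_\nu^+$ and
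$$
\sum_x\nu(x)=\delta,\quad \|\nu\|_1\le3,\quad \|\nu\|_\infty\le C\zeta/D,\quad \|T_\nu^\pm\|\le\gamma. \eqno(2.7)
$$

Divide the positions $1,\dots,j$, where $j\le j_*$, into $t$ consecutive non-empty {\it words} of lengths $j_1,\dots,j_t$. Let $\pi$ be a pairing of the positions. We call its pairs {\it chords} and also regard $\pi$ as an involution. If each chord $c$ carries a function $\nu_c$ on $\CV$, the {\it weight} of $\pi$ is
$$
Q(\pi)=\sum_{(x_c)}\ \prod_c\nu_c(x_c)\prod_{a=1}^t\Tr\prod_{p\in{\rm word}\ a}\Psi_{x_{c(p)}}, \eqno(2.8)
$$
where $c(p)$ is the chord containing $p$. Unless stated otherwise, $\nu_c=\nu$. Then $\E\prod_a\Tr Z^{j_a}=\sum_\pi Q(\pi)$. A term of (2.8) is a system of $t$ walks on $\CV$ with steps $x_{c(p)}$. The system is even, because its steps come in pairs, and it contributes only if every walk is closed.

\subsection{Ladders and reduction}

A {\it link} is a pair $\{p,p+1\}$ of positions in the same word. It is a {\it ladder link} of $\pi$ if its image under $\pi$ is a different link. Let $\CL(\pi)$ be the set of ladder links. We say that $\pi$ is {\it adapted} to a set $A$ of links if $A\subset\CL(\pi)$ and $\pi A=A$.

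The links of $A$ join the positions into $j-|A|$ intervals, which we call {\it blocks}. A pairing adapted to $A$ maps every block monotonically onto a block. The two blocks are different, since otherwise $\pi$ would fix a position or a link. The pair of blocks has {\it direction} $+$ or $-$ according as the map is increasing or decreasing. Blocks of length one are given the direction $+$.

By (2.1) there are real functions $\nu_\ell^\pm$ such that $(T_\nu^\pm)^\ell=T^\pm_{\nu_\ell^\pm}$. Therefore two paired intervals of length $\ell$ and direction $\pm$ can be replaced in (2.8) by a single chord carrying $\nu_\ell^\pm$. This is our reduction procedure.

\vs{\bf Definition 2.1.} {\it A real function $f$ on $\CV$ is admissible if
$$
\|f\|_1\le1,\qquad\|f\|_\infty\le\omega/D,\qquad \Big|\sum_xf(x)\Big|\le\omega .
$$}

\noindent{\bf Lemma 2.1.} {\it There is a constant $C$ such that for all $0<\eta<1$ and $1\le\ell\le j_*$ the functions $\nu_\ell^\pm/(CD^\eta\gamma^{\eta\ell})$ are admissible.}

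\vs{\it Proof.} For $\ell=1$ use (2.7). Let $\ell\ge2$ and $T=T_\nu^\pm$. The trace norm of $T^\ell$ is at most $\gamma^{\ell-2}\|T\|_{HS}^2\le C\gamma^\ell D\omega$. Taking the trace against $\Psi_x\otimes\Psi_x$ or $\Psi_x\otimes\Psi_x^T$ gives $\|\nu_\ell^\pm\|_\infty\le C\gamma^\ell\omega/D$. Taking it against the flip of the two factors gives $|\sum\nu_\ell^+|\le C\gamma^\ell\omega$. The function $\nu_\ell^-$ is the $\ell$-th convolution power of $\nu$, so its sum is $\delta^\ell$.

For the $\ell^1$-norm we have two bounds. First, $\|\nu_\ell^\pm\|_1\le\|T^\ell\|_{HS}\le D\gamma^\ell$. Second,
$$
T^\ell=(\kappa T^\pm_\mu)^\ell-\sum_{i=0}^{\ell-1}T^i\,T^\pm_{\mu_0}\,(\kappa T^\pm_\mu)^{\ell-1-i}.
$$
The first term corresponds to a function of $\ell^1$-norm at most $\kappa^\ell\le2$. The sum has bounded Hilbert--Schmidt norm, because $\|T^\pm_{\mu_0}\|_{HS}\le2$, $\|T^\pm_\mu\|\le1$ and $\|T\|\le\gamma$. Hence $\|\nu_\ell^\pm\|_1\le\min(C,D\gamma^\ell)\le C(D\gamma^\ell)^\eta$. $\diamond$

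\subsection{Instants of broken tree structure}

The following families of pairings will be summed without taking absolute values.

\vs{\bf Definition 2.2.} {\it A typed system consists of $N\le j_*$ positions in $t$ words, a type $\tau$ assigned to each position, an involution $\tau\mapsto\bar\tau$ on the types, and admissible functions $\nu_\tau=\nu_{\bar\tau}$. Its pairings are those in which every chord joins two types $\tau$ and $\bar\tau$. Such a chord carries $\nu_\tau$.}

\vs Suppose that the positions are also divided into $K$ intervals, called {\it arcs}, and that positions of the same type lie in the same arc. Then the arc $F(p)$ containing the partner of $p$ is the same for all pairings of the system. A {\it jump} of $F$ is a position $p$ with $F(p)\ne F(p+1)$. The next statement is the main result of this section.

\vs{\bf Lemma 2.2.} {\it If $F$ has at least $B$ jumps, then the sum of the weights of all pairings of the typed system satisfies}
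$$
\Big|\sum_\pi Q(\pi)\Big|\le C^N D^{2(K+t)}\,D^{-\eps B/24}. \eqno(2.9)
$$

\noindent{\it Proof.} For every position whose partner lies in its own arc, prescribe whether it is the left or the right end of its chord. This splits the pairings into at most $2^N$ groups. Fix one of them.

Choose an order of the arcs and read them in this order, each from left to right. Following \cite{KV}, call a position {\it marked} if it is read before its partner, and {\it non-marked} otherwise. The marking is the same for all pairings of the group, and it characterizes the group. Cut the arcs at the ends of the words into $P\le K+t$ {\it pieces}. A {\it BTS-instant} is a marked position followed in the same piece by a non-marked one.

At least $B-P$ jumps join two positions of the same piece. Let the order of the arcs be uniformly random. The two positions of such a jump are marked differently with probability $1/3$ if both partners lie in other arcs, and with probability $1/2$ otherwise. So for some order there are at least $(B-P)/3$ changes of marking inside the pieces. The two kinds of change alternate along a piece. Hence this order has at least $B/6-P$ BTS-instants. We fix it.

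Let $b_{\tau,x}$ and $b^*_{\tau,x}$ be bosonic annihilation and creation operators on a Fock space $\cal F$. Choose complex square roots $\alpha_\tau=\alpha_{\bar\tau}$ of $\nu_\tau$ and put
$$
a_\tau=\sum_x\alpha_\tau(x)\Psi_x\otimes b_{\tau,x},\qquad
a^+_\tau=\sum_x\alpha_\tau(x)\Psi_x\otimes b^*_{\tau,x}.
$$
We work in $({\mathbb C}^D)^{\otimes P}\otimes\cal F$. A position of type $\tau$ is represented by $a_\tau$ if it is marked and by $a^+_{\bar\tau}$ if it is not, with $\Psi_x$ acting on the tensor factor of its piece. Multiply these operators from left to right in the order of reading, and let $\cal O$ be the vacuum expectation of the product. This is an operator on $({\mathbb C}^D)^{\otimes P}$. By Wick's formula, the sum of $Q(\pi)$ over the group equals $\Tr(U{\cal O})$, where $U$ permutes cyclically the tensor factors belonging to each word. Its modulus is at most $D^P\|{\cal O}\|$.

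Only states with at most $N/2$ particles occur in $\cal O$. The commutation relations give
$$
a_\tau a^+_{\tau'}=\delta_{\tau\tau'}\sum_x\nu_\tau(x)+
\sum_{x,y}\alpha_\tau(x)\alpha_{\tau'}(y)\,\Psi_x\Psi_y\otimes b^*_{\tau',y}b_{\tau,x}. \eqno(2.10)
$$
On states with $r$ particles the last term is a sum of $r$ copies of the one-particle operator $\sum\alpha_\tau(x)\alpha_{\tau'}(y)\Psi_x\Psi_y\otimes|y\rangle\langle x|$. Conjugation by the unitary $\sum\Psi_x\otimes|x\rangle\langle x|$ turns it into the scalar matrix with entries
$$
\alpha_{\tau'}(y)\,(-1)^{\langle x,y\rangle}\,\alpha_\tau(x).
$$
The Hadamard matrix $((-1)^{\langle x,y\rangle})$ has norm $D$, and $|\alpha_\tau|^2\le\omega/D$. So the one-particle operator has norm at most $\omega$. On the relevant states we obtain
$$
\|a_\tau a^+_{\tau'}\|\le N\omega\le D^{-\eps/4}.
$$
The same computation gives $\|(a^+_\tau)^*a^+_\tau\|\le\|\nu_\tau\|_1+N\omega\le2$. Also $a_\tau$ is the adjoint of an operator of the same form as $a_\tau^+$. Thus every factor has norm at most $\sqrt2$, and every BTS-instant gives a product of two factors of norm at most $D^{-\eps/4}$. These products do not overlap, and (2.9) follows. $\diamond$

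\vs A word is {\it isolated} if all its positions are paired among themselves. When the words are short we use a different estimate.

\vs{\bf Lemma 2.3.} {\it In any typed system, the sum of the weights of the pairings without isolated words is at most $(C\log D)^N(D\omega N)^{t/2}$ in modulus.}

\vs{\it Proof.} Put $Y_\tau=\sum_x\alpha_\tau(x)\xi_{\tau,x}\Psi_x$. Here the $\xi_{\tau,x}$ are standard Gaussian variables, real if $\tau=\bar\tau$ and complex otherwise, and independent apart from the relation $\xi_{\bar\tau,x}=\overline{\xi_{\tau,x}}$. Let $G_a$ be the trace of the product of the matrices $Y_\tau$ along the word $a$, of length $N_a$. The sum in question is $\E\prod_a(G_a-\E G_a)$.

The Khintchine inequality for matrices \cite{T} gives $\E\|Y_\tau\|\le C\sqrt{\log D}$. Since $\|Y_\tau\|\le\|Y_\tau\|_{HS}\le\sqrt\omega\,|\xi|$ and $N\omega\le1$, Gaussian concentration gives the same bound for the $L^N$-norm of $\|Y_\tau\|$. For any matrix $B$,
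$$
\sum_x|\nu_\tau(x)|\,|\Tr\Psi_xB|^2\le\omega\|B\|_{HS}^2\le D\omega\|B\|^2 .
$$
So $|\nabla G_a|$ is bounded by $\sqrt{D\omega}$ times a sum of $N_a$ products, each of $N_a-1$ norms $\|Y_\tau\|$. We use the Maurey--Pisier inequality $\|G-\E G\|_p\le C\sqrt p\,\|\,|\nabla G|\,\|_p$, $p\ge1$ \cite{P}. With $p_a=N/N_a$ it gives
$$
\|G_a-\E G_a\|_{p_a}\le(C\log D)^{N_a}\sqrt{D\omega N}.
$$
H\"older's inequality completes the proof. $\diamond$

\section{Estimates of the sums over walks}

In subsections 3.1 and 3.2 we fix a set $A$ of links with $N$ blocks and a small $\eta>0$. We write
$$
\Lambda=D^{2\eta N}\gamma^{\eta j/2},\qquad S(A)=\sum_{\pi:\ \CL(\pi)=A}Q(\pi).
$$
We denote by $S^\circ(A)$ the same sum over the pairings without isolated words. By Lemma 2.1, if a pairing is reduced to at most $3N/2$ chords, then their functions can be made admissible at the total cost of the factor $\Lambda$.

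\subsection{The weight of one pairing}

{\bf Lemma 3.1.} {\it If $\CL(\pi)=A$, then $|Q(\pi)|\le\Lambda D^{2t-N/54}$. If moreover $t=1$ and two chords of $\pi$ cross, then $|Q(\pi)|\le C\Lambda D\zeta$.}

\vs{\it Proof.} In each pair of blocks keep the two extreme chords and reduce the chords between them, if any, to one. We get a pairing $\pi'$ of the same weight with $k\le3N/2$ chords. Its ladder links are exactly the $2k-N$ links inside the blocks. Take out the factor $\Lambda$, so that all functions are admissible.

Let $M$ be the $k\times k$ matrix over ${\mathbb F}_2$ with $M_{cc'}=1$ when the chords $c,c'$ cross, the words being written one after another. Let $s$ be the number of chords that are links. Let $X,Y$ be disjoint sets of chords such that the submatrix $M[X,Y]$ is invertible and $r=|X|=|Y|$ is as large as possible. We first show that
$$
|Q(\pi')|\le D^t\omega^{s+r}. \eqno(3.1)
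$$
A chord that is a link crosses nothing and gives the factor $\sum_x\nu_c(x)$, of modulus at most $\omega$. By (2.1), the product of the traces in (2.8) equals
$$
D^t\,(-1)^{\sum_{c<c'}M_{cc'}\langle x_c,x_{c'}\rangle}
$$
times the indicator that the steps of each word sum to zero. This indicator is an average of products of characters of the individual $x_c$. Fix these characters and all $x_c$ with $c\notin X\cup Y$. What remains is the bilinear form of a Hadamard matrix of size $D^{2r}$, evaluated on two vectors of norm at most $(\omega/D)^{r/2}$. It is at most $\omega^r$. This proves (3.1).

Next we bound $s+r$ from below. For distinct $z,z'\notin X\cup Y$, the maximality of $r$ gives
$$
M_{zz'}=M[z,Y]\,M[X,Y]^{-1}M[X,z'].
$$
Define a diagonal matrix $\Delta$ by the same formula for $z=z'$, and by zero on $X\cup Y$. Deleting the rows $Y$ and the columns $X$ of $M+\Delta$ leaves a matrix of rank $r$. So ${\rm rank}(M+\Delta)\le3r$.

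Place the $2k$ positions on the boundary of a disc and attach a band along each chord $c$, twisted if $\Delta_{cc}=1$. The resulting surface has
$$
k+1-{\rm rank}(M+\Delta)
$$
boundary components \cite{Mo}. Each of the $2k$ gaps between neighbouring positions lies on one component. At most $t$ components contain a gap that is not a link. Among the others, at most $s$ contain a single gap. A component containing exactly two gaps consists of two ladder links, so the number $u$ of these components is at most $k-N/2$. The total number of components is therefore at most
$$
t+s+u+(2k-2u)/3\le t+s+k-N/6 .
$$
It follows that $s+r\ge N/18-t/3$. Since $\omega\le D^{-1/3}$, the first assertion follows from (3.1).

If $\pi$ has a crossing, then two of the extreme chords that we kept also cross. They carry the function $\nu$. Take them as $X$ and $Y$ in the proof of (3.1). They contribute $D\|\nu\|_2^2\le C\zeta$. $\diamond$

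\subsection{Classes of pairings}

The condition $\CL(\pi)=A$ does not define a typed system. We use the identity
$$
{\bf 1}\{\CL(\pi)=A\}=\sum_{A'\cap A=\emptyset}(-1)^{|A'|/2}\,
{\bf 1}\{\pi\hbox{ is adapted to $A$ and to $A'$}\}. \eqno(3.2)
$$
It holds because, for $\pi$ adapted to $A$, the sets $A'$ that contribute are the unions of two-element orbits of $\pi$ in $\CL(\pi)\setminus A$. There are at most $2^N$ sets $A'$. The blocks of $A\cup A'$ are strings of blocks of $A$; we call them {\it superblocks}.

\vs{\bf Lemma 3.2.} {\it We have $|S^\circ(A)|\le\Lambda\,(C\log D)^N(D\omega N)^{t/2}$.}

\vs{\it Proof.} Fix $A'$ in (3.2) and prescribe the direction of every superblock, in at most $2^N$ ways. Let the type of a superblock be its direction together with the sequence of the lengths of its blocks. The conjugate type is the same for the direction $+$ and has the reversed sequence for the direction $-$. After reduction of each superblock to one position, the pairings under consideration are exactly those of this typed system. Now apply Lemmas 2.1 and 2.3. $\diamond$

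\vs{\bf Lemma 3.3.} {\it There is $c>0$, depending only on $\eps$, such that}
$$
|S(A)|\le\Lambda D^{9t-cN}. \eqno(3.3)
$$

\noindent{\it Proof.} Let $R=\lceil D^{\eps/200}\rceil$ and $h=\lceil200/\eps\rceil$. For $0\le i\le h$, divide the $N$ blocks into consecutive {\it arcs of level $i$}, of $R^{h+1-i}$ blocks each; the last arc may be shorter. There is one arc of level $0$. Each arc consists of at most $R$ arcs of the next level, and each level has at most $K=N/R+1$ arcs.

For $\pi$ adapted to $A$, let $f_i(u)$ be the arc of level $i$ that contains the partner of the block $u$. Let $B_i$ be the number of jumps of $f_i$. Note that $f_i$ determines $f_0,\dots,f_{i-1}$. Put $\theta_i=2^{i-h}/200$. We distinguish two cases.

\vs I. {\it $B_i\le\theta_iN$ for all $i$.} There are at most $2^NN^{N/200+1}$ possibilities for $f_h$. Given $f_h$, each block has at most $R$ possible partners and two directions. By Lemma 3.1 and $N\le D$, these pairings contribute at most
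$$
4^ND^{N/200+1}R^N\cdot\Lambda D^{2t-N/54}\le\Lambda\,C^ND^{3t-N/100}. \eqno(3.4)
$$

\noindent II. {\it There is a first level $i$ with $B_i>\theta_iN$.} We put the pairings with the same $i$ and the same function $f_i=f$ into one class. A class contains every $\pi$ with $\CL(\pi)=A$ and $f_i=f$.

Let us count the classes with given $i$ and $B_i=B$. If $f_{l-1}$ is known, then $f_l$ is determined by its jumps and by one of $R$ values on each of its $B_l+1$ intervals of constancy. Also $\sum_{l<i}B_l\le\theta_iN<B$. So there are at most
$$
2^{hN}R^{2B+h} \eqno(3.5)
$$
such classes.

To sum over one class, use (3.2) and fix $A'$ and the directions. Describe each block $u$ by the triple consisting of its length, its own arc of level $i$, and $f(u)$. The type of a superblock is its direction together with the sequence of the triples of its blocks. To form the conjugate type, exchange the last two entries of every triple, and reverse the sequence if the direction is $-$. The pairings of this typed system are exactly those that are adapted to $A$ and $A'$, have the prescribed directions, and satisfy $f_i=f$. We may assume that there is at least one.

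Assign each superblock to the arc of its first block. Superblocks of the same type are then in the same arc, so the function $F$ of Lemma 2.2 is defined. A jump of $f$ inside a superblock corresponds to an end of an arc inside the partner superblock. There are at most $K$ such jumps. On a superblock without them, $F$ coincides with $f$. Hence $F$ has at least $B-3K$ jumps. By Lemmas 2.1 and 2.2, the sum over the class is at most
$$
\Lambda\,C^ND^{3(K+t)}D^{-\eps B/24}
$$
in modulus. We multiply by (3.5) and use $R^{2B}\le4^ND^{\eps B/100}$, $R^h\le D^2$ and $D^{N/R}\le C^N$. Summing over $i$ and $B>\theta_0N$, we find that case II contributes at most
$$
\Lambda\,C^ND^{8t-\eps\theta_0N/40}.
$$
Together with (3.4), this proves (3.3). $\diamond$

\subsection{Moments of $Z$ and the position of the edge}

{\bf Lemma 3.4.} {\it One can choose $\delta\in[-\omega,\omega]$ so that $\kappa=1+O(D^{\eta'}\zeta)$ for every $\eta'>0$, and so that the following holds with a constant $\rho<1$. For $1\le j\le j_*$,
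$$
|\E\tr Z^j|\le\omega\rho^j,\qquad\Big|\sum_{i=1}^j\E\tr Z^i\Big|\le\omega\rho^j. \eqno(3.6)
$$
For positive integers $j_a$ with $j=j_1+\dots+j_t\le j_*$,}
$$
\Big|\E\prod_{a=1}^t(\tr Z^{j_a}-\E\tr Z^{j_a})\Big|\le\rho^j\big(D^{-2/3-\eps/8}\sqrt t\,\big)^t. \eqno(3.7)
$$

\noindent{\it Proof.} Let $N_0=22/c$. Take $\eta\le c/8$ so small that $\eta'=4\eta N_0$ is less than $\eps/8$; it can be arbitrarily small. Choose $0<z<1$ such that $\rho=(1+z)\gamma^{\eta/2}<1$. Summing over all sets of links, we have
$$
\sum_Az^{N}\le(1+z)^j. \eqno(3.8)
$$
In particular, at most $z^{-N_0t}(1+z)^j$ sets $A$ have $N<N_0t$.

If $N\ge N_0t$, then (3.3) gives
$$
|S(A)|\le D^{-2t}z^N\gamma^{\eta j/2}. \eqno(3.9)
$$
By inclusion--exclusion over the isolated words, $S^\circ(A)$ is a signed sum of $2^t$ products of sums of the form $S$, taken over disjoint groups of words. The bound (3.3) is multiplicative. So (3.9) holds for $2^{-t}S^\circ(A)$ as well. If $N<N_0t$, then Lemma 3.2 gives
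$$
|S^\circ(A)|\le D^{3\eta N_0t}\gamma^{\eta j/2}(D\omega N_0t)^{t/2}.
$$
Therefore $\sum_A|S^\circ(A)|\le\rho^j(D^{\eta'}\sqrt{D\omega t}\,)^t$. Dividing by $D^t$, we get (3.7) for every $\delta$.

Now let $t=1$. Odd moments vanish, and $\E\tr Z^2=\delta$. Let $j\ge4$. A set $A$ with $N<N_0$ admits a bounded number of pairings. Those with a crossing are bounded by Lemma 3.1, and the others have weight $D\delta^{j/2}$. With (3.8) and (3.9) this yields
$$
|\E\tr Z^j|\le C(D^{\eta'}\zeta+\delta^2)\rho^j,\qquad4\le j\le j_*. \eqno(3.10)
$$
Thus the continuous function $\sum_{j=1}^{j_*}\E\tr Z^j$ of $\delta$ equals $\delta+O(D^{\eta'}\zeta+\delta^2)$. It changes sign on $[-\omega,\omega]$. We choose $\delta$ so that
$$
\sum_{j=1}^{j_*}\E\tr Z^j=0. \eqno(3.11)
$$
Then $\delta=O(D^{\eta'}\zeta)=o(\omega)$, and (3.6) follows from (3.10) and (3.11). $\diamond$

\section{Moments and extreme eigenvalues of Pauli ensembles}

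\subsection{Main result and the scheme of the proof}

If $\sigma=1$, put $\beta=1$ when $J$ is the identity and $\beta=4$ when $J$ is symplectic. In all other cases put $\beta=2$. Let $\lambda_1\ge\lambda_2\ge\dots$ be the eigenvalues of $H$. For $\beta=4$ they are double, and we list each pair once. Let $D_\beta$ be the number of listed eigenvalues, so that $D_1=D_2=D$ and $D_4=D/2$.

\vs{\bf Theorem 4.1.} {\it Consider a sequence of Pauli ensembles {\rm(2.2)} of a fixed symmetry type that satisfy {\rm(2.4)} and {\rm(2.5)}, with $D\to\infty$. There are non-random numbers $\lambda_*$, with
$$
\lambda_*=2+O\big(D^{1+\eta}\max_x\mu(x)\big)\quad\hbox{for every }\eta>0,
$$
such that for every fixed $k$ the vector
$$
\big(D_\beta^{2/3}(\lambda_i-\lambda_*)\big)_{1\le i\le k}
$$
converges in distribution to the $k$ largest points of the {\rm Airy}$_\beta$ process. In particular, its first coordinate converges to the Tracy--Widom law of index $\beta$.}

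\vs{\it Remarks.}

1. We normalize the Airy$_\beta$ process as in \cite{RRV}. For the reference ensemble $W$ the conclusion is classical, with $\lambda_*=2$ \cite{F,TW}. Indeed, for $\sigma\in\{0,1\}$ the matrix $W$ is the GUE, GOE or GSE. For $\sigma=-1$ the squares of its positive eigenvalues form a Laguerre unitary ensemble with parameter $\pm1/2$.

2. The edge is $\lambda_*=2/\sqrt\kappa$, where $\kappa$ is defined by (3.11). If $\max\mu\le D^{-5/3-\eps}$, one can take $\lambda_*=2$.

3. Since $-H$ has the same law as $H$, the theorem also describes the ground state energy and the lowest excitations.

\vs{\it Scheme of the proof.} Define the Chebyshev polynomials $P_\ell$ by $P_0=1$, $P_1(\lambda)=\lambda$ and $P_{\ell+1}=\lambda P_\ell-P_{\ell-1}$. We compare their traces for $\sqrt\kappa H$ and $W$. By (2.6), it suffices to show that adding $Z$ to $W$ has no effect in the limit. This is done in the next lemma, with the help of Lemma 3.4. The Appendix derives Theorem 4.1 from it.

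\vs{\bf Lemma 4.1.} {\it Fix $r\ge1$ and let $L=O(D^{1/3})$. With the sums taken over $1\le\ell_1,\dots,\ell_r\le L$,}
$$
\sum\Big|\E\prod_{a=1}^r\Tr P_{\ell_a}(W)\Big|\le CD^{2r/3}, \eqno(4.1)
$$
$$
\sum\Big|\E\prod_{a=1}^r\Tr P_{\ell_a}(\sqrt\kappa H)-\E\prod_{a=1}^r\Tr P_{\ell_a}(W)\Big|\le CD^{2r/3-\eps/8}. \eqno(4.2)
$$

\subsection{Graphs and their skeletons}

The matrix $P_\ell(W+Z)$ is the sum of all words of length $\ell$ in the letters $W$ and $Z$, of length one, and the letter $-{\bf 1}$, of length two. Condition on $Z$ and apply Wick's formula to $W$. We call the two terms of (2.3) the {\it straight} and the {\it twisted} contraction. The straight contraction of two neighbouring letters $W$ gives $\bf 1$. By inclusion--exclusion, the letters $-{\bf 1}$ remove exactly the terms that contain such a contraction.

Represent each of the $r$ words by a polygon whose sides are its letters $W$. The letters $Z$ sit in the corners, and the beginning of the word is a {\it root} placed in a corner. Glue the sides according to the contractions, with opposite orientations for the straight ones and equal orientations for the twisted ones. This gives a ribbon graph, each component of which contains a root. A word without $W$ gives an isolated vertex.

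The vertices correspond to the closed loops of matrix indices. Let $j_v$ be the number of letters $Z$ at the vertex $v$. If $\sigma\ne0$, then $Z^\#=\sigma Z$, so the letters $Z$ can be moved along a loop at the cost of a sign. The factors $J$ on a loop multiply to $\pm{\bf 1}$. Hence in all cases the value of a term is
$$
\pm D^{\#{\rm vertices}-\#{\rm edges}}\prod_v\tr Z^{j_v}. \eqno(4.3)
$$
Call $v$ {\it loaded} if $j_v\ge1$. The cancellation above means that every vertex of degree one is loaded or carries a root. The terms without loaded vertices sum to $\E\prod\Tr P_{\ell_a}(W)$.

At each loaded vertex, write $\tr Z^{j_v}$ as its mean plus its fluctuation, and expand the product. The loaded vertices are thereby divided into {\it mean} and {\it fluctuating} ones. The {\it skeleton} of a term is obtained by erasing the vertices of degree two that are neither loaded nor rooted. It records the roots and the kinds of the vertices. It does not record the lengths of the edges or the numbers of letters $Z$ in the corners.

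For a skeleton with $E$ edges and $V$ vertices put $s=E+r$. Then $V\le s\le CD^{1/3}$. The number of such skeletons is at most
$$
C^ss^{E-V}. \eqno(4.4)
$$
To see this, choose a spanning tree in each component and orient the vertices so that its edges are untwisted. Cut the remaining $g\le E-V+r$ edges. There are at most $C^s$ possibilities for the resulting plane forest, with the kinds of its vertices and the roots. There are at most $(4g)^g$ ways to rejoin the cut edges. Finally, $s^r\le C^s$.

\subsection{Proof of Lemma 4.1}

We need one cancellation. Consider a mean vertex of degree one without a root, and call it a {\it mean leaf}. Let its load be $j$ and let its skeleton edge have length $k$. Together they form a subword $W^kZ^jW^k$ with nested straight contractions, which contributes the scalar $\E\tr Z^j$. Sum over $k,j\ge1$ with $i=2k+j$ fixed. This changes neither the rest of the term nor the lengths $\ell_a$. Since odd moments vanish, the result is zero for odd $i$ and $\sum_{j=1}^{i-2}\E\tr Z^j$ for even $i$. By (3.6) it is at most $C\omega\rho^i$ in modulus.

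We do this at all mean leaves and then take absolute values. Suppose that the skeleton has $t$ fluctuating vertices and $u$ mean vertices, of which $u_1$ are mean leaves. Put $x=D^{1/3}$. The lengths of the $E-u_1$ edges that do not end at a mean leaf can be chosen in at most
$$
\binom{rL}{E-u_1}\le C^s(x/s)^{E-u_1}
$$
ways. The factors $\rho^j$ in (3.6) and (3.7) make the sum over all loads at most $C^s$. Lemma 3.4 applies because $rL\le j_*$. So the total contribution of the skeleton, over all $\ell_a\le L$, is at most
$$
C^s\,x^{3(V-E)}\,(x/s)^{E-u_1}\,x^{-u}\,(x^{-2}\sqrt s\,)^t\,D^{-\eps(u+t)/8}. \eqno(4.5)
$$

Let $d_v$ be the degree of $v$ and $r_v$ its number of roots. Since $3V-2E=\sum_v(3-d_v)$, we can write (4.5) as
$$
C^ss^{V-E}\,x^{2r}\,D^{-\eps(u+t)/8}\prod_v\phi_v,\qquad
\phi_v=x^{3-d_v-2r_v}\,s^{-1}\chi_v,
$$
where
$$
\chi_v=\begin{cases}
1&\hbox{if $v$ is not loaded},\\
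x^{-2}s&\hbox{if $v$ is a mean leaf},\\
x^{-1}&\hbox{if $v$ is another mean vertex},\\
x^{-2}\sqrt s&\hbox{if $v$ is fluctuating}.
\end{cases}
$$
An isolated vertex is both rooted and loaded, because $\ell_a\ge1$. A vertex of degree one or two is rooted or loaded. Therefore
$$
\phi_v\le1\ \ (d_v\le1),\qquad\phi_v\le s^{-1/2}\ \ (d_v=2),\qquad
\phi_v\le x^{3-d_v}s^{-1/2}\ \ (d_v\ge3).
$$
As $s\le Cx$, this gives $\phi_v\le C^{d_v}s^{-d_v/6}$ whenever $d_v\ge2$. All but at most $r$ edges have an endpoint of degree at least two. Hence $\prod_v\phi_v\le C^ss^{-(E-r)/6}$.

Multiply by (4.4) and sum over $V$ and $E$. The series $\sum_sC^ss^{-(s-2r)/6}$ converges. The skeletons with $u+t=0$ give (4.1), and those with $u+t\ge1$ give (4.2). $\diamond$

\section{The SYK model and one more example}

{\bf Theorem 5.1.} {\it Let $H$ be the SYK Hamiltonian {\rm(1.1)} on one parity sector, with $q$ even and $2\le q\le n-2$. Let $n\to\infty$ with $n$ modulo $8$ and $q$ modulo $4$ fixed.

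{\rm(a)} If $\binom nq\ge D^{4/3+\eps}$ for some fixed $\eps>0$, then the conclusion of Theorem 4.1 holds, with $\lambda_*=2+O(D^{1+\eta}/\binom nq)$ for every $\eta>0$. If $4$ divides $q$, then $\beta=1$ for $n\equiv0$ and $\beta=4$ for $n\equiv4$ modulo $8$. In all other cases $\beta=2$.

{\rm(b)} If $\binom nq=o(D^{4/3})$, then $D^{2/3}(\lambda_1-\lambda_*)$ is not tight for any non-random sequence $\lambda_*$.}

\vs Let $\alpha_*\approx0.174$ be the point of $(0,1/2)$ where the binary entropy equals $2/3$. If $q/n\to\alpha\le1/2$, then (a) applies for $\alpha>\alpha_*$ and (b) for $\alpha<\alpha_*$. For $0.265\le\alpha\le1/2$ one can take $\lambda_*=2$.

\vs{\it Proof.} (a) Let $\CS_+$ be our sector and $\CS_-$ the other one. On $\CS_+$ the operators of a set and of its complement agree up to sign. Let $\CV$ be the space of even subsets modulo complementation, with $\langle I,I'\rangle=|I\cap I'|$ modulo $2$. Then (2.1) holds, and $H$ has the law (2.2), where $\mu$ is the image of the uniform measure on the sets of size $q$. Since $\max\mu\le2/m$, condition (2.4) holds with a smaller $\eps$.

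By the classification of real Clifford algebras, there is an antiunitary operator $\Theta$ commuting with all $\psi_i$. It satisfies $\Theta^2={\bf 1}$ for $n\equiv0$ and $\Theta^2=-{\bf 1}$ for $n\equiv4$ modulo $8$ (see \cite{YLX}). We have $\Theta\Psi_I\Theta^{-1}=(-1)^{|I|/2}\Psi_I$. If $4$ divides $n$, then $\Theta$ preserves $\CS_+$. In a suitable basis it is complex conjugation followed by $J$, and we take $\sigma=(-1)^{q/2}$. Otherwise $\Theta$ exchanges the sectors, and we take $\sigma=0$. This gives the stated values of $\beta$.

To check (2.5), consider the map ${\cal T}B=m^{-1}\sum_{|I|=q}\Psi_IB\Psi_I$ on the matrices over $\CS_+\oplus\CS_-$. The monomials $\prod_{i\in K}\psi_i$, $K\subset\{1,\dots,n\}$, form an orthogonal basis of eigenvectors. The eigenvalue is the average of $(-1)^{|I\cap K|}$ over $I$. If $K$ is neither empty nor full, choose $a\in K$ and $b\notin K$. The transposition of $a$ and $b$ reverses the sign whenever $I$ contains exactly one of them. So the eigenvalue has modulus at most
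$$
1-\frac{2q(n-q)}{n(n-1)}\le\gamma_0<1,
$$
because our assumption keeps $q/n$ away from $0$ and $1$. The two remaining monomials span the projections on $\CS_\pm$.

The operator $T_\mu^-$ is the restriction of $\cal T$ to the matrices over $\CS_+$. The unitary map $u\otimes v\mapsto|u\rangle\langle\Theta v|$ identifies $T_\mu^+$ with the restriction of $(-1)^{q/2}\cal T$ to the operators from $\Theta\CS_+$ to $\CS_+$. For $\sigma\ne0$ it sends the range of $\Pi^+$ to the multiples of the identity. For $\sigma=0$ its image is orthogonal to both projections. This proves (2.5).

(b) Here $q\ne n/2$, so the $\Psi_I$ are orthogonal. Write $H=\varrho\hat H$ with $\varrho=|g|/\sqrt m$. Then $\varrho$ and $\hat H$ are independent, and the density of $\varrho$ is at most $C\sqrt m$. Since $\tr\hat H^2=1$ and the law of $\hat H$ is symmetric, $\lambda_1(\hat H)\ge1$ with probability at least $1/2$. Hence, for every fixed $y$,
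$$
{\bf P}\{|\lambda_1-\lambda_*|\le yD^{-2/3}\}\le\frac12+Cy\sqrt m\,D^{-2/3}=\frac12+o(1).\quad\diamond
$$

Theorem 4.1 also applies to the quantum $p$-spin glass of \cite{ES}. Here $D=2^n$, and $\mu$ is uniform on the $3^p\binom np$ tensor products of Pauli matrices with exactly $p$ non-trivial factors. Time reversal of all spins has square $(-1)^n$ and gives $\sigma=(-1)^p$. The eigenvalues of $T_\mu^-$ are the numbers $\sum_x\mu(x)(-1)^{\langle x,y\rangle}$. If $y\ne0$, fix a site where $y$ is non-trivial. With probability $p/n$ the string $x$ is non-trivial there, and the sign from that site then has conditional mean $-1/3$. So these eigenvalues have modulus at most $1-2p/(3n)$. The operator $T_\mu^+$ is treated as above. We conclude that the edge statistics are Airy$_\beta$ whenever $3^p\binom np\ge D^{4/3+\eps}$. Here $\beta=2$ for odd $p$, while for even $p$ we have $\beta=1$ or $4$ according as $n$ is even or odd.

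\section{Appendix}

We deduce Theorem 4.1 from Lemma 4.1. Let $\xi_D$ be the point process of all eigenvalues of $\sqrt\kappa H$, with multiplicities, in the variable $y=D^{2/3}(\lambda-2)$. The corresponding process of $W$ converges to a limit $\xi^0$. This is the Airy$_\beta$ process, doubled and rescaled when $\beta=4$.

We use two known facts about $\xi^0$. For $t>0$, all moments of $\int e^{ty}d\xi^0$ are finite \cite{GS,S}. Also, $\xi^0$ is determined by its moment measures. Indeed, the Airy$_\beta$ correlation functions are determinants or Pfaffians of locally bounded kernels \cite{F}, so the number of points in a bounded interval has exponential moments.

For $a\ge0$ put $u_a=P_\ell/(\ell+1)$ with $\ell=\lfloor aD^{1/3}\rfloor$, and let $w=u_1^4+u_{\sqrt2}^4$. Locally uniformly in $y$,
$$
u_a(2+yD^{-2/3})\to s_a(y)=\frac{\sinh(a\sqrt y)}{a\sqrt y},\qquad s_0=1.
$$
The limit $w_\infty=s_1^4+s_{\sqrt2}^4$ of $w$ is strictly positive.

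The $P_\ell$ are orthonormal for the semicircle law, $|P_\ell|\le\ell+1$ on $[-2,2]$, and the integral of $P_\ell^4$ equals $\ell+1$. Let $p$ be a polynomial of degree $O(D^{1/3})$ that is bounded on $[-2,2]$ uniformly in $D$. Then $wp=\sum_\ell c_\ell P_\ell$ with $|c_\ell|\le C(\ell+1)/D$. Thus $c_0\Tr P_0=O(1)$, and all $c_\ell$ are $O(D^{-2/3})$. Lemma 4.1 shows that for any such polynomials $p_1,\dots,p_r$,
$$
\E\prod_{i=1}^r\Tr(wp_i)(\sqrt\kappa H)=\E\prod_{i=1}^r\Tr(wp_i)(W)+o(1)=O(1). \eqno(6.1)
$$
Taking $p=1$, we see that the processes $\xi_D$ are tight in the vague topology and that their largest points are bounded above in probability. Let $\xi$ be the limit of a subsequence.

Now take $p_a(\lambda)=w(\lambda)(1+u_a(\lambda))(2+\lambda)/4$. We claim that outside the window $|\lambda-2|\le YD^{-2/3}$,
$$
|p_a|\le\vartheta\,(1+u_{a+9}^2), \eqno(6.2)
$$
where $\vartheta\to0$ when first $D\to\infty$ and then $Y\to\infty$. There are three regions.
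\begin{itemize}
\item If $|\lambda|\le2-YD^{-2/3}$, then $w\le C/Y^2$, since $|P_\ell(2\cos\varphi)|\le1/|\sin\varphi|$.
\item If $|\lambda+2|\le YD^{-2/3}$, then $2+\lambda$ tends to zero and the other factors are bounded.
\item If $|\lambda|=2\cosh\theta\ge2+YD^{-2/3}$, then $D^{1/3}\theta\ge\sqrt Y/2$. Here we use the bounds $\frac14e^{\ell\theta/2}\le|P_\ell(\lambda)|/(\ell+1)\le e^{\ell\theta}$.
\end{itemize}

By (6.1), the trace of $w(1+u_{a+9}^2)$ has bounded moments of all orders. So (6.2) allows us to pass to the limit in (6.1), and we obtain
$$
\E\prod_{i=1}^r\int w_\infty^2(1+s_{a_i})\,d\xi=\E\prod_{i=1}^r\int w_\infty^2(1+s_{a_i})\,d\xi^0 \eqno(6.3)
$$
for all $a_i\ge0$. The integrands are non-negative. For $t>0$, the function $e^{ty}$ is the average of $s_a(y)$ with respect to the probability density
$$
\frac{a^2}{2\sqrt\pi\,t^{3/2}}\,e^{-a^2/4t},\qquad a>0 .
$$
By Tonelli's theorem, (6.3) remains true with $e^{t_iy}$ in place of $s_{a_i}$, for all $t_i\ge0$, and its right-hand side is finite. By multilinearity, the measures $\prod_iw_\infty^2(y_i)\,\E\xi^{\otimes r}$ and $\prod_iw_\infty^2(y_i)\,\E(\xi^0)^{\otimes r}$ have the same finite Laplace transform on $[0,\infty)^r$. Hence they coincide.

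Since $w_\infty>0$, the processes $\xi$ and $\xi^0$ have the same moment measures, and therefore the same law. No points of $\xi_D$ escape to $+\infty$, so its $k$ largest points converge as well. Finally, $\sqrt\kappa\,\lambda-2=\sqrt\kappa\,(\lambda-\lambda_*)$ with $\lambda_*=2/\sqrt\kappa$, and $\kappa$ is estimated in Lemma 3.4. Theorem 4.1 is proved. $\diamond$

\end{document}
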